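\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,tcolorbox}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{open}{Open Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\type}{type}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}

\title{Approximate Polymorphisms and Same-Set Hitting\\ over Arbitrary Alphabets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Functions $f_1,\ldots,f_m$ form a polymorphism of a predicate $P$ if they map the columns of any matrix whose rows satisfy $P$ to a tuple satisfying $P$. They form an approximate polymorphism if this happens with probability close to $1$ when the rows are drawn independently from a distribution $\mu$ with support $P$.

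We prove two results for predicates of any arity over any finite alphabet.
\begin{enumerate}
\item If $P$ is pairwise connected, then being an approximate polymorphism depends only on the marginals of $\mu$. Our theorem proves the same-set hitting conjecture, which originates in work of H\k{a}z{\l}a, Holenstein and Mossel, for all pairwise connected distributions with any number of steps. In particular, for every $k\le p$, a dense subset of $\mathbb{F}_p^n$ contains a constant fraction of the $k$-term progressions with common difference in $\{0,1\}^n$.
\item If the exact polymorphisms of $P$ are juntas or certificates, then approximate polymorphisms are polynomially close to exact ones.
\end{enumerate}
The first result uses no inverse theorem. We prove an exponential XOR lemma for multiplayer games, and deduce that $m$-wise correlations are analytic in the distribution, uniformly in the dimension. We then use hypergraph removal to show that the limiting analytic functions vanish everywhere or nowhere.
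\end{abstract}

\section{Introduction}

Fix finite alphabets $\Sigma_1,\ldots,\Sigma_m$, where $m\ge2$, and a predicate $P\subseteq\Sigma_1\times\cdots\times\Sigma_m$ in which every letter occurs. An element $\omega\in P^n$ is an $n\times m$ matrix whose rows satisfy $P$, and we write $\pi_j\omega\in\Sigma_j^n$ for its $j$th column. Let $Q\subseteq\Delta_1\times\cdots\times\Delta_m$ be a second predicate over finite alphabets, possibly equal to $P$. A tuple $f$ of functions $f_j\colon\Sigma_j^n\to\Delta_j$ is a \emph{polymorphism} if
\[
 (f_1(\pi_1\omega),\ldots,f_m(\pi_m\omega))\in Q\qquad\text{for all }\omega\in P^n.
\]
It is a \emph{$\delta$-approximate polymorphism} with respect to a distribution $\mu$ on $P$ if this holds with probability at least $1-\delta$ for $\omega\sim\mu^n$. Two tuples $f,g$ are \emph{$\eps$-close} if $\Pr_{\mu_j^n}[f_j\ne g_j]\le\eps$ for all $j$, where $\mu_j$ is the $j$th marginal of $\mu$.

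These notions arise in at least two places.
\begin{enumerate}
\item \textbf{Property testing and social choice.} Linearity testing and the quantitative Arrow theorem say, for particular predicates, that approximate polymorphisms are close to exact ones. Chase, Filmus, Minzer, Mossel and Saurabh~\cite{CFMMS} proved this for the graph of any Boolean function. They asked about general predicates, about larger alphabets, and about the dependence of $\delta$ on $\eps$. Alekseev and Filmus~\cite{AF} handled all Boolean predicates, and conjectured the same statement for every finite alphabet.
\item \textbf{Additive combinatorics.} If $Q=\{0,1\}^m\setminus\{(1,\ldots,1)\}$, then an approximate polymorphism is a tuple of sets spanning few copies of the pattern $P$. The pattern could be, for example, an arithmetic progression with a restricted common difference.
\end{enumerate}

Exact polymorphisms do not depend on $\mu$, and closeness depends only on its marginals. So a tuple which is close to an exact polymorphism is an approximate polymorphism for \emph{every} distribution on $P$ with these marginals. A general theory therefore has to answer the following question.
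\begin{tcolorbox}
Does an approximate polymorphism remain one when $\mu$ is replaced by another distribution on $P$ with the same marginals?
\end{tcolorbox}
This question is already hard. If the second distribution is supported on the constant tuples $(a,\ldots,a)$, it becomes the same-set hitting problem of H\k{a}z{\l}a, Holenstein and Mossel~\cite{HHM}, which contains Szemer\'edi's theorem in $\mathbb{F}_p^n$. A positive answer to that problem is conjectured in~\cite[Conjecture 4]{Haz}.

\subsection{Main results}

\subsubsection{Changing the distribution}

The predicate $P$ is \emph{pairwise connected} if for all $j\ne k$, the bipartite graph on $\Sigma_j\sqcup\Sigma_k$ with edges $\{(\pi_jp,\pi_kp):p\in P\}$ is connected. For a distribution $\kappa$ on $P$ and real-valued functions $f_j$, let
\[
 \Lambda_\kappa(f)=\E_{\omega\sim\kappa^n}\Bigl[\prod_{j=1}^m f_j(\pi_j\omega)\Bigr].
\]

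\begin{theorem}\label{thm:main}
Let $P$ be pairwise connected. Let $\mu,\nu$ be distributions on $P$ with the same marginals, where $\mu$ has full support. For every $\eps>0$ there exists $\delta>0$ such that for all $n$ and all $f_j\colon\Sigma_j^n\to[0,1]$,
\[
 \Lambda_\nu(f)\ge\eps\quad\Longrightarrow\quad\Lambda_\mu(f)\ge\delta.
\]
\end{theorem}

Applying this to the indicators of $f_1=a_1,\ldots,f_m=a_m$, for each $a\notin Q$, answers the question above.

\begin{corollary}
Let $P,\mu,\nu$ be as in Theorem~\ref{thm:main}, and let $Q$ be arbitrary. For every $\eps>0$ there exists $\delta>0$ such that every $\delta$-approximate polymorphism with respect to $\mu$ is an $\eps$-approximate polymorphism with respect to $\nu$.
\end{corollary}

If $\nu$ is supported on constant tuples then $\Lambda_\nu(g,\ldots,g)=\E[g^m]\ge\E[g]^m$. This proves the same-set hitting conjecture for pairwise connected distributions.

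\begin{corollary}\label{cor:hitting}
Let $\mu$ be a distribution on $\Sigma^m$ with equal marginals, whose support is pairwise connected and contains all constant tuples. For every $\alpha>0$ there exists $\beta>0$ such that $\Lambda_\mu(g,\ldots,g)\ge\beta$ for all $n$ and all $g\colon\Sigma^n\to[0,1]$ with $\E[g]\ge\alpha$.
\end{corollary}

The predicate $\{(x,x+a,\ldots,x+(k-1)a):x\in\mathbb{F}_p,\ a\in\{0,1\}\}$ is pairwise connected for $k\le p$, since every non-zero element generates $\mathbb{F}_p$. We obtain a counting version of Szemer\'edi's theorem with restricted differences.

\begin{corollary}\label{cor:ap}
For every prime $p$, $2\le k\le p$ and $\alpha>0$ there exists $\beta>0$ such that every $A\subseteq\mathbb{F}_p^n$ of density at least $\alpha$ satisfies
\[
 \Pr_{x\in\mathbb{F}_p^n,\ a\in\{0,1\}^n}[x,x+a,\ldots,x+(k-1)a\in A]\ge\beta.
\]
\end{corollary}

\subsubsection{Analyticity and an XOR lemma}

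A \emph{cycle} of $P$ is a function $\eta\colon P\to\mathbb{R}$ all of whose $m$ marginals vanish. Cycles are the directions in which a distribution can move without changing its marginals. They form a vector space which has a basis of integer cycles. Theorem~\ref{thm:main} rests on the following two results.

\begin{theorem}\label{thm:analytic}
Let $P$ be pairwise connected, let $\mu$ have full support, and let $\eta_1,\ldots,\eta_D$ be a basis of integer cycles. There exist $r,C>0$ such that for all $n$ and all $f_j\colon\Sigma_j^n\to[-1,1]$, the function $\Phi(t)=\Lambda_{\mu+t_1\eta_1+\cdots+t_D\eta_D}(f)$ satisfies
\[
 |\partial^\beta\Phi(t)|\le C^{|\beta|+1}|\beta|!\qquad\text{for all }t\in[-r,r]^D\text{ and all multi-indices }\beta.
\]
\end{theorem}

\begin{theorem}\label{thm:xor}
Let $P$ be pairwise connected, let $\mu$ have full support, and let $\tau$ map $P$ to the unit circle. Suppose that for some integer cycle $\eta$, the number $\prod_p\tau(p)^{\eta(p)}$ is not a root of unity. Then there exists $\rho<1$ such that for all $n$ and all complex-valued $f_j$ bounded by $1$,
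\[
 \Bigl|\E_{\omega\sim\mu^n}\Bigl[\prod_{i=1}^n\tau(\omega_i)\prod_{j=1}^mf_j(\pi_j\omega)\Bigr]\Bigr|\le\rho^n.
\]
\end{theorem}

\subsubsection{Closeness to exact polymorphisms}

Our last result needs no connectivity, and instead makes an assumption on the exact polymorphisms. A tuple of functions is a \emph{$K$-junta} if together they depend on at most $K$ rows.

\begin{theorem}\label{thm:junta}
Let $P,Q$ be arbitrary, let $\mu$ have full support, and let $V_j\subseteq\Delta_j$. Suppose that every polymorphism $g$ in which each $g_j$ attains all values in $V_j$ is a $K$-junta. Then there exists $C$ such that the following holds for all $0<\eps\le1/3$.

If $f$ is an $\eps^C$-approximate polymorphism and $\Pr[f_j=a]\ge\eps$ for all $j$ and all $a\in V_j$, then $f$ is $\eps$-close to a polymorphism which is a $K$-junta.
\end{theorem}

Call $g$ a \emph{certificate} if the product of the ranges of $g_1,\ldots,g_m$ is contained in $Q$. If every polymorphism is a $K$-junta or a certificate, then every $\eps^{O(1)}$-approximate polymorphism is $\eps$-close to an exact one. Indeed, let $V_j$ consist of the values that $f_j$ attains with probability at least $\eps/|\Delta_j|$. If $\prod_jV_j\subseteq Q$, replace all other values of $f_j$ by an element of $V_j$. Otherwise Theorem~\ref{thm:junta} applies.

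\subsubsection{Comparison to previous work}

\begin{enumerate}
\item \textbf{Same-set hitting.} It is proved in~\cite{HHM} for $m=2$, and for larger $m$ when the maximal correlation between each step and the remaining ones is less than $1$. This excludes progressions. Bhangale, Khot, Liu and Minzer~\cite{BKLM26} recently proved it for $m=3$ when $\mu$ has no embedding into $\mathbb{Z}$. Their result covers $3$-term progressions with differences in $\{0,1,2\}^n$, and they leave open the case $k=3$ of Corollary~\ref{cor:ap}. The density Hales--Jewett theorem gives the existence of one non-trivial progression, but the usual averaging argument does not turn existence into counting for these patterns.
\item \textbf{Inverse theorems.} The argument of~\cite{BKLM26} starts from a description of the functions with large correlation. Such descriptions are given in~\cite{BKLM6} for pairwise connected ternary predicates, and in~\cite{BKLM7} for predicates with no Abelian embedding. The general pairwise connected case is posed as a problem in~\cite{Min}. We do not use these results.
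\item \textbf{Impossibility theorems.} Keller~\cite{Kel} proved a polynomial version of Arrow's theorem. Over larger alphabets, \cite{AF} treats ``flexible'' predicates through a regularity lemma, and Filmus~\cite{Fil} treats classification aggregation. Theorem~\ref{thm:junta} gives polynomial bounds for all the trivial domains defined in~\cite{Fil}, flexible or not.
\end{enumerate}
We do not prove the full conjecture of~\cite{AF}, nor same-set hitting without pairwise connectivity. The proof of Theorem~\ref{thm:main} uses compactness, and gives no explicit value of $\delta$.

\subsection{Techniques: Theorem~\ref{thm:main}}

\paragraph{Excluding zeros.} By Theorem~\ref{thm:analytic}, a sequence of counterexamples gives an analytic function $\gamma(t)=\lim\Lambda_{\mu+t\eta}$ with $\gamma(0)=0$. The density Hales--Jewett theorem lets us choose $\eta$ so that $\gamma$ is not identically zero. Now count pairs of patterns which share a column. We can perturb the two patterns separately, so this count is analytic in two parameters $t,t'$, and it is at most $\min(\gamma(t),\gamma(t'))$. Analyticity improves the minimum to a product. Thus pairs of patterns occur with probability $O(\gamma^2)$, which hypergraph removal forbids as $\gamma\to0$.

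\paragraph{Analyticity.} We design a game in which every row hides a sign. From $L$ rows whose signs sum to $S$, the players can produce any number of independent samples from $\mu+hS\eta$. The XOR lemma says that they cannot correlate with $e^{\ii S}$. Hence $\Phi$ has exponentially little mass at frequencies of order $L$.

\paragraph{The XOR lemma.} One application of Cauchy--Schwarz removes a player and duplicates all the others, so in general it makes no progress. It does make progress when the views of the players are given by elements of a $2$-group, since then each duplicate coincides with a remaining player. To reach this situation, we use pairwise connectivity to replace a player by the other vertices of a cube. A combinatorial lemma shows that finitely many such replacements suffice.

\paragraph{Paper organization} Section~\ref{sec:prel} lists the results that we quote. Section~\ref{sec:main} deduces Theorem~\ref{thm:main} from Theorem~\ref{thm:analytic}, Section~\ref{sec:analytic} deduces that theorem from Theorem~\ref{thm:xor}, and Section~\ref{sec:xor} proves Theorem~\ref{thm:xor}. Section~\ref{sec:junta}, which is independent of these, proves Theorem~\ref{thm:junta}. Section~\ref{sec:open} contains open questions.

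\section{Preliminaries}\label{sec:prel}

We identify sets with their indicator functions. A function is \emph{$1$-bounded} if its absolute value is at most $1$. Maps on letters are applied to strings entry by entry.

A \emph{combinatorial line} in $[m]^L$ is obtained from a word over $[m]\cup\{*\}$ containing at least one $*$. Its $j$th point results from replacing every $*$ by $j$.

\begin{theorem}[Density Hales--Jewett~\cite{FK}]\label{thm:dhj}
For all $m$ and $\eps>0$ there exists $L$ such that every subset of $[m]^L$ of density at least $\eps$ contains a combinatorial line.
\end{theorem}

We use the hypergraph removal lemma of Gowers~\cite{Gow} and of Nagle, R\"odl, Schacht and Skokan~\cite{NRS,RS}, in the form given by Tao~\cite{Tao}.

\begin{theorem}[Hypergraph removal]\label{thm:removal}
For all $m$ and $\eps>0$ there exists $\delta>0$ such that the following holds. Let $E_1,\ldots,E_m$ be subsets of a product of $m$ finite sets, where $E_j$ does not depend on the $j$th coordinate. If $\bigcap_jE_j$ has density less than $\delta$, then it is covered by sets $B_1,\ldots,B_m$ of density at most $\eps$, where $B_j$ does not depend on the $j$th coordinate.
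\end{theorem}

\begin{definition}[Box norm]
Let $v_1,\ldots,v_d$ be independent random variables. Take two independent copies $v_k^0,v_k^1$ of each, and let $v^u=(v_1^{u_1},\ldots,v_d^{u_d})$ for $u\in\{0,1\}^d$. The \emph{box norm} is given by $\|g\|_\square^{2^d}=\E[\prod_u\mathcal{C}^{|u|}g(v^u)]$, where $\mathcal{C}$ is complex conjugation.
\end{definition}

The Gowers--Cauchy--Schwarz inequality (see~\cite{Gow}) gives
\begin{equation}\label{eq:gcs}
 \Bigl|\E\prod_ug_u(v^u)\Bigr|\le\prod_u\|g_u\|_\square,\qquad
 \Bigl|\E\Bigl[g\prod_{k=1}^db_k\Bigr]\Bigr|\le\|g\|_\square,
\end{equation}
where each $b_k$ is $1$-bounded and does not depend on $v_k$.

\section{Changing the distribution}\label{sec:main}

In this section we prove Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:analytic}. It suffices to consider sets. Indeed, if $\Lambda_\nu(f)\ge\eps$ then the sets $A_j=\{f_j\ge\eps/2\}$ satisfy $\Lambda_\nu(A)\ge\eps/2$ and $\Lambda_\mu(f)\ge(\eps/2)^m\Lambda_\mu(A)$. Given sets $A=(A_1,\ldots,A_m)$, let $F(\omega)=\prod_jA_j(\pi_j\omega)$.

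Let $\cK$ be the set of distributions with support $P$ and with the same marginals as $\mu$. It is a convex open subset of a translate of the space of cycles. The distribution $\nu$ may lie on its boundary, and the first lemma moves it inside.

\begin{lemma}\label{lem:inside}
For every $\eps>0$ there exist $L$ and $\eps'>0$ such that if $\Lambda_\nu(A)\ge\eps$, then $\Lambda_{(1-s)\nu+s\mu}(A)\ge\eps'$ for some $s\in\{1/L,2/L,\ldots,1\}$.
\end{lemma}

For the second lemma, let $P_j=\{(p,p')\in P^2:\pi_jp=\pi_jp'\}$. This is a predicate of arity $2m-1$, with coordinates $\pi_jp$ and $\pi_kp,\pi_kp'$ for $k\ne j$. For a distribution $\lambda$ on $P_j$, let
\[
 N_\lambda(A)=\E_{(\omega,\omega')\sim\lambda^n}[F(\omega)F(\omega')].
\]
Given a distribution $\kappa$ on $P$, define $\kappa^{(j)}$ on $P_j$ as follows. Sample $p\sim\kappa$. With probability $1/m$, sample $p'\sim\kappa$ conditioned on $\pi_jp'=\pi_jp$, and otherwise let $p'=p$.

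\begin{lemma}\label{lem:pairs}
For every $M$ there exists $\gamma_0>0$, depending only on $m$ and $M$, such that if $\Lambda_\kappa(A)\le\gamma_0$ then $\sum_jN_{\kappa^{(j)}}(A)\ge M\Lambda_\kappa(A)^2$.
\end{lemma}

We first deduce the theorem, and then prove the two lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Each $P_j$ is pairwise connected. For the pair of coordinates $\pi_kp,\pi_kp'$, the graph contains all edges $(a,b)$ such that $a,b\in\Sigma_k$ have a common neighbor in $\Sigma_j$, including all edges $(a,a)$. So it is connected. For every other pair, the tuples with $p=p'$ already give a connected graph. Let $\cK_j$ be the set of distributions with support $P_j$ whose $2m-1$ marginals are those of $\mu^{(j)}$. Note that $\kappa^{(j)}\in\cK_j$ for all $\kappa\in\cK$.

Suppose that there is a sequence of tuples $A$ with $\Lambda_\nu(A)\ge\eps$ and $\Lambda_\mu(A)\to0$. Theorem~\ref{thm:analytic} applies at every point of $\cK$ and of each $\cK_j$. By the Arzel\`a--Ascoli theorem, along a subsequence the functions $\kappa\mapsto\Lambda_\kappa(A)$ and $\lambda\mapsto N_\lambda(A)$ converge to real analytic functions $\Lambda$ on $\cK$ and $N_j$ on $\cK_j$. We have $\Lambda(\mu)=0$, and Lemma~\ref{lem:inside} shows that $\Lambda(\mu+\eta)>0$ for some $\mu+\eta\in\cK$. Hence $\gamma(t)=\Lambda(\mu+t\eta)$ is analytic near $[0,1]$ and not identically zero, and so
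\[
 \gamma(t)=ct^k+O(|t|^{k+1})\qquad\text{for some }c>0\text{ and }k\ge1.
\]

Consider the distributions $\lambda\in\cK_j$ under which $p\sim\mu+t\eta$ and $p'\sim\mu+t'\eta$ for some reals $t,t'$. They form an open subset of an affine space, containing $\mu^{(j)}$. Adding the cycle
\[
 (p,p')\mapsto\eta(p)\mu(p')/\mu_j(\pi_jp)
\]
changes $t$ but not $t'$, since the $j$th marginal of $\eta$ vanishes. Symmetrically, we can change $t'$ alone. So $t,t'$ extend to a system of affine coordinates centered at $\mu^{(j)}$.

In these coordinates, $0\le N_j\le\min(\gamma(t),\gamma(t'))$. Therefore every monomial in the Taylor series of $N_j$ is divisible both by $t^k$ and by $t'^k$, and $N_j=O(|tt'|^k)$ near $\mu^{(j)}$. The distribution $(\mu+t\eta)^{(j)}$ has $t'=t$, and tends to $\mu^{(j)}$ as $t\to0$. Consequently
\[
 \sum_jN_j\bigl((\mu+t\eta)^{(j)}\bigr)=O(t^{2k})=O(\gamma(t)^2)\qquad\text{as }t\to0^+.
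\]
But by Lemma~\ref{lem:pairs}, for every $M$ the left-hand side is at least $M\gamma(t)^2$ when $t>0$ is small enough. Since $\gamma(t)>0$ for such $t$, this is a contradiction.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:inside}}

Let $L$ be given by Theorem~\ref{thm:dhj} for $\eps/2$. Assign each row independently and uniformly to one of $L$ blocks. Sample $\omega\sim\mu^n$, and for each $j$ sample $\omega^{j}\sim\nu^n$ conditioned on $\pi_j\omega^{j}=\pi_j\omega$. For $w\in[m]^L$, let $\omega^w$ be the matrix which agrees with $\omega^{w_\ell}$ on the $\ell$th block. Since $\mu$ and $\nu$ have the same marginals, $\omega^w\sim\nu^n$.

The set $\{w:F(\omega^w)=1\}$ has expected density at least $\eps$. With probability at least $\eps/2$ its density is at least $\eps/2$, and then it contains a line. Hence some fixed line is contained in it with probability at least $\eps'=\eps/(2(m+1)^L)$.

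Let $\omega^*$ agree with $\omega$ on the blocks marked $*$ in this line, and with the matrices of the line on all other blocks. If $w$ is the $j$th point of the line then $\pi_j\omega^*=\pi_j\omega^w$. So $F(\omega^*)=1$ with probability at least $\eps'$. Finally, $\omega^*\sim((1-s)\nu+s\mu)^n$, where $s$ is the fraction of blocks marked $*$. \qed

\subsection{Proof of Lemma~\ref{lem:pairs}}

A related use of the removal lemma, for counting blow-ups of a triangle, appears in~\cite{SY}.

Sample $\omega\sim\kappa^n$, and assign each row independently and uniformly to one of the blocks $I_1,\ldots,I_m$. Condition on the blocks and on $\pi_j(\omega|_{I_j})$ for all $j$. The variables $v_j=\omega|_{I_j}$ remain independent, and $A_j(\pi_j\omega)$ does not depend on $v_j$. In this conditional product space, let $\Gamma=\E[F]$ and $R_j=\E[(\E_{v_j}F)^2]$. Averaging over the conditioning gives $\E[\Gamma]=\gamma:=\Lambda_\kappa(A)$ and $\E[R_j]=N_{\kappa^{(j)}}(A)$.

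Let $\delta$ be given by Theorem~\ref{thm:removal} for $\eps=1/(4mM)$. If $\Gamma<\delta$ and the $v_j$ are uniformly distributed, then
\[
 \Gamma\le\sum_j\E\bigl[B_j\cdot\E\nolimits_{v_j}F\bigr]\le\sum_j\sqrt{\eps R_j}\le\Bigl(m\eps\sum_jR_j\Bigr)^{1/2},
\]
and so $\sum_jR_j\ge4M\Gamma^2$. This inequality extends to rational weights by duplicating points, and to all weights by continuity. If instead $\Gamma\ge\delta$, then $R_j\ge\Gamma^2\ge\delta\Gamma$.

One of the two cases contributes at least $\gamma/2$ to $\E[\Gamma]$. If it is the first, then $\sum_j\E[R_j]\ge M\gamma^2$ by Cauchy--Schwarz. If it is the second, then $\sum_j\E[R_j]\ge\delta\gamma/2$, which is at least $M\gamma^2$ for $\gamma\le\gamma_0:=\delta/(2M)$. \qed

\section{Analyticity}\label{sec:analytic}

In this section we prove Theorem~\ref{thm:analytic}, assuming Theorem~\ref{thm:xor}. The XOR lemma enters through the following estimate, whose bound does not involve $n$.

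\begin{lemma}\label{lem:wave}
Let $P$ be pairwise connected, and let $\eta\ne0$ be an integer cycle. There exist $B\ge1$ and $0<\rho<1$ such that the following holds for all $n$ and all $f_j\colon\Sigma_j^n\to[-1,1]$.

If $S$ is a sum of $L$ independent uniform signs, $\kappa$ is a distribution on $P$, and $BL|h|\le\min_p\kappa(p)$, then
\[
 \bigl|\E\bigl[e^{\ii S}\Lambda_{\kappa+hS\eta}(f)\bigr]\bigr|\le\rho^L.
\]
\end{lemma}
\begin{proof}
Choose an integer $B>\max_p|\eta(p)|$. For $a\in\{\pm1\}$, let $\Omega_a$ be the set of lists of length $B|P|$ in which each $p\in P$ appears exactly $B+a\eta(p)$ times. We regard $\Omega=\Omega_1\sqcup\Omega_{-1}$ as a predicate of arity $m$, whose $j$th coordinate is obtained by applying $\pi_j$ to the list. Since $\eta$ is a cycle, this coordinate is an ordering of a multiset that does not depend on $a$. By symmetry it is a uniformly random ordering when the list is uniform in $\Omega_a$. Thus $\zeta=|\Omega_{-1}|1_{\Omega_1}-|\Omega_1|1_{\Omega_{-1}}$ is an integer cycle of $\Omega$.

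We claim that $\Omega$ is pairwise connected. Fix $j\ne k$. Call two distinct letters of $\Sigma_j$ adjacent if they equal $\pi_jp,\pi_jp'$ for some $p,p'$ with $\pi_kp=\pi_kp'$. If an ordering has these letters in two positions, then it comes from a list in $\Omega_1$ which has $p,p'$ in these positions. Exchanging the two entries transposes the letters and preserves the $k$th coordinate. Since the adjacency graph is connected and every letter appears, such transpositions connect all orderings. This proves the claim.

Sample from $\Omega$ by choosing a uniform sign $a$ and then a uniform list in $\Omega_a$, and let $\tau=e^{\ii a}$. The number $\prod\tau^\zeta=e^{2\ii|\Omega_1||\Omega_{-1}|}$ is not a root of unity. Let $\rho$ be given by Theorem~\ref{thm:xor}.

Replacing $h$ by $-h$ conjugates the expectation in the lemma, so assume that $h\ge0$. Given $L$ lists whose signs sum to $S$, generate the $n$ rows of a matrix $\omega$ independently. With probability $B|P|Lh$, a row is a random entry of a random one of the $L$ lists. Otherwise it is drawn with probabilities proportional to $\kappa(p)-BLh$. Given the lists, each row equals $p$ with probability
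\[
 \kappa(p)-BLh+Lh\bigl(B+\eta(p)S/L\bigr)=\kappa(p)+hS\eta(p).
\]
So the expectation in the lemma equals $\E[e^{\ii S}\prod_jf_j(\pi_j\omega)]$. Now fix the random choices used to generate $\omega$, which are independent of the lists. Then $f_j(\pi_j\omega)$ is a function of the $j$th coordinates of the $L$ lists, and Theorem~\ref{thm:xor} gives the bound $\rho^L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:analytic}]
Below, $C$ denotes constants depending only on $P$, $\mu$ and the basis. Choose $r\le1/8$ so small that $\mu+\sum_lt_l\eta_l\ge\mu/2$ on $[-4r,4r]^D$; there $|\Phi|\le1$. By Lemma~\ref{lem:wave}, after decreasing $r$ there is $\rho<1$ such that
\begin{equation}\label{eq:wave}
 \bigl|\E[e^{\ii S}\Phi(t+hSe_l)]\bigr|\le\rho^L\qquad\text{for }t\in[-3r,3r]^D,\ l\in[D],\ L|h|\le r.
\end{equation}

Fix an integer $s\ge1$. We use the standard cutoff functions for testing analyticity~\cite[Sections 1.4 and 8.4]{Hor}. There is a smooth $\chi\colon\mathbb{R}^D\to[0,1]$ which equals $1$ on $[-r,r]^D$, is supported in $[-2r,2r]^D$, and satisfies $|\partial_l^b\chi|\le(Cs)^b$ for all $l$ and $b\le2s$. (In each variable, convolve an indicator with $2s$ bumps of width $r/(2s)$.) We claim that
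\begin{equation}\label{eq:decay}
 \Bigl|\int\chi(t)\Phi(t)e^{\ii\langle\xi,t\rangle}\,dt\Bigr|\le\min\bigl(1,(Cs/\|\xi\|_\infty)^s\bigr).
\end{equation}
Taking $s=|\beta|+D+1$, Fourier inversion then gives $|\partial^\beta(\chi\Phi)|\le(Cs)^s$, and the theorem follows.

To prove~\eqref{eq:decay}, choose $l$ with $|\xi_l|=\|\xi\|_\infty$, and let $L=\lfloor r|\xi_l|\rfloor$. The bound $1$ is trivial, so we can assume that $L/s$ exceeds a large constant. Let $h=1/\xi_l$, and let $(Tg)(t)=\frac12(g(t+he_l)+g(t-he_l))$. If $g$ is supported in $[-3r,3r]^D$, then a change of variables and~\eqref{eq:wave} show that
\begin{equation}\label{eq:window}
 \Bigl|\int(T^Lg)(t)\Phi(t)e^{\ii\langle\xi,t\rangle}\,dt\Bigr|\le\rho^L\|g\|_\infty.
\end{equation}
We decompose $\chi$ using the polynomial identity
\[
 1=T^L\sum_{b<s}\binom{L+b-1}{b}(1-T)^b+(1-T)^s\sum_{b<L}\binom{s+b-1}{b}T^b,
\]
which says that a coin of bias $T$ reaches either $L$ heads or $s$ tails first. For $b\le s$, the function $(1-T)^b\chi$ is supported in $[-3r,3r]^D$. It is bounded by $h^{2b}\|\partial_l^{2b}\chi\|_\infty\le y^b$, where $y=(Cs/L)^2$.

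By~\eqref{eq:window}, the first sum contributes at most $\rho^L(1-y)^{-L}$ to~\eqref{eq:decay}. Since $L/s$ is large, this is at most $\rho^{L/2}\le(Cs/L)^s$. The terms of the second sum are supported in $[-4r,4r]^D$, and contribute at most
\[
 \binom{s+L-1}{s}y^s\le(2eL/s)^sy^s\le(Cs/L)^s.\qedhere
\]
\end{proof}

\section{The XOR lemma}\label{sec:xor}

In this section we prove Theorem~\ref{thm:xor}. Adding a coordinate with a one-letter alphabet if necessary, we assume that $d:=m-1\ge2$.

\begin{definition}[Games]
A \emph{game} consists of a finite set $\Omega$ with a distribution of full support, a \emph{phase} $\tau$ mapping $\Omega$ to the unit circle, and finitely many maps $s$ on $\Omega$, called \emph{views}. It \emph{decays} if there exists $\rho<1$ such that $|\E_{\omega\in\Omega^n}[\prod_i\tau(\omega_i)\prod_sf_s(s\omega)]|\le\rho^n$ for all $n$ and all $1$-bounded functions $f_s$.
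\end{definition}

We have to show that the game $P$, with views $\pi_1,\ldots,\pi_m$, decays. It is always enough to find a decaying game inside a given one.

\begin{lemma}\label{lem:pullback}
Let $\iota\colon\Omega'\to\Omega$ be a map of games which preserves phases. Suppose that for every view $s$ of $\Omega$, the map $s\circ\iota$ is a function of some view of $\Omega'$. If $\Omega'$ decays then so does $\Omega$.
\end{lemma}
\begin{proof}
The distribution on $\Omega$ is a mixture in which the image of the distribution on $\Omega'$ has some weight $\alpha>0$. Condition on the set $I$ of rows drawn from this component, and on all other rows. The conditional expectation is at most $\rho^{|I|}$ in absolute value, and $\E[\rho^{|I|}]=(1-\alpha+\alpha\rho)^n$.
\end{proof}

In particular, decay does not depend on the distribution, and we need not specify it.

\begin{definition}[Trees of cubes]
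A map on $\{0,1\}^a$ is \emph{thin} if it depends on at most one bit. A \emph{tree of depth $0$} with root $x\in\Sigma$ is the letter $x$, which is also its only leaf. A \emph{tree of depth $t+1$} with root $x$ is a thin map $u\mapsto x_u$ from $\{0,1\}^d$ to $\Sigma$ with $x_0=x$, together with a tree of depth $t$ with root $x_u$ for each $u\ne0$. Its leaves are the leaves of these subtrees.

An element of the game $P^{[t]}$ is a tuple $p\in P$ together with a tree of depth $t$ over $\Sigma_j$ with root $\pi_jp$, for each $j$. Its phase is $\tau(p)$. The views are the $m(2^d-1)^t$ leaves.
\end{definition}

\begin{definition}[Permutation games]
Let $G$ be a set of permutations of a finite set $Z$. A \emph{$G$-game} is a game on $Z\times\{0,1\}$ whose views are $(z,a)\mapsto\sigma^az$ for $\sigma\in G$. It is \emph{twisted} if $\prod_z\tau(z,0)/\tau(z,1)$ is not a root of unity.
\end{definition}

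Theorem~\ref{thm:xor} follows at once from Lemma~\ref{lem:pullback} and the next three lemmas.

\begin{lemma}\label{lem:trees}
If $P^{[t]}$ decays for some $t$, then $P$ decays.
\end{lemma}

\begin{lemma}\label{lem:embed}
For some $t$ and some finite $2$-group $G$, there is a map from a twisted $G$-game to $P^{[t]}$ which satisfies the conditions of Lemma~\ref{lem:pullback}.
\end{lemma}

\begin{lemma}\label{lem:twogroup}
If $G$ is a finite $2$-group, then every twisted $G$-game decays.
\end{lemma}

\subsection{Proof of Lemma~\ref{lem:trees}}

We use a box norm over a random partition of the rows, similar to the swap norm of~\cite{BKLM6}. Taking powers of Markov operators plays the role of the path trick used there. Substituting a dual function back into a correlation is an idea from~\cite{PP}, which Manners~\cite{Man} calls stashing.

Fix $j$, and index the bits of $\{0,1\}^d$ by the coordinates $k\ne j$. Let $T_k$ be the Markov operator on $(\Sigma_j,\mu_j)$ which takes a step to $\Sigma_k$ and back according to $\mu$. It is positive semidefinite. By pairwise connectivity, there is an even $\ell$ such that all entries of every $T_k^\ell$ are positive.

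Define a random thin map as follows: choose $k\ne j$ uniformly, sample $y_0\sim\mu_j$ and $y_1\sim T_k^\ell(y_0,\cdot)$, and output $u\mapsto y_{u_k}$. Every thin map has positive probability. Doing this independently in each of the $n$ rows gives strings $x_u\in\Sigma_j^n$, each with distribution $\mu_j^n$. Let
\[
 \|g\|^{2^d}=\E\Bigl[\prod_u\mathcal{C}^{|u|}g(x_u)\Bigr].
\]
Let $I_k$ be the set of rows that chose $k$. Given these sets and the midpoints of all the walks, this expression is the $2^d$th power of a box norm. So~\eqref{eq:gcs} and Jensen's inequality show that for $1$-bounded $g_u$,
\begin{equation}\label{eq:cube-control}
 \Bigl|\E\prod_ug_u(x_u)\Bigr|\le\min_u\|g_u\|.
\end{equation}

\paragraph{The norm controls the game.} Let $\Psi(f)$ be the expectation in Theorem~\ref{thm:xor}. We claim that
\begin{equation}\label{eq:game-control}
 |\Psi(f)|^{\ell^d}\le\|f_j\|.
\end{equation}
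Condition on the partition and on $\pi_k(\omega|_{I_k})$ for all $k\ne j$. The blocks $\omega|_{I_k}$ are independent, and $f_k(\pi_k\omega)$ does not depend on the $k$th block. The phase is a product of functions of single blocks, and since $d\ge2$, each of them ignores some block. By~\eqref{eq:gcs} and Jensen's inequality, $|\Psi(f)|^{2^d}$ is at most the expression defining $\|f_j\|^{2^d}$, with each $T_k^\ell$ replaced by $T_k$.

We now restore the powers one at a time. Grouping the factors according to $u_k$, the expression is an average of terms $\langle H,T_k^{\otimes I_k}H\rangle$, where $H$ is $1$-bounded. If $T$ is positive semidefinite and $\|H\|_2\le1$, then $\langle H,T^\ell H\rangle\ge\langle H,TH\rangle^\ell$. So after each replacement the average is at least the $\ell$th power of its previous value. This proves~\eqref{eq:game-control}.

\paragraph{Iterated dual functions.} Let $\cD_0$ be the set of $1$-bounded functions on $\Sigma_j^n$. Let $\cD_{t+1}$ be the set of functions $x\mapsto\E[\prod_{u\ne0}g_u(x_u)\mid x_0=x]$ with all $g_u\in\cD_t$. Say that a functional $\cL(g)=\E[Hg]$, where $H$ is $1$-bounded, is \emph{$c$-controlled} if $|\cL(g)|^c\le\|g\|$ for all $g\in\cD_0$.

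We claim that if $\cL$ is $c$-controlled and $|\cL(g)|\ge\delta$ for some $g\in\cD_0$, then $|\cL(g')|\ge\delta^{C}$ for some $g'\in\cD_t$, where $C$ depends only on $c,d,t$. This is trivial for $t=0$. For the inductive step, $\cL(\overline H)=\E|H|^2\ge\delta^2$, and so $\|H\|\ge\delta^{2c}$. Therefore, with $g_u=\mathcal{C}^{|u|}H$,
\[
 \E\Bigl[H(x_0)\prod_{u\ne0}g_u(x_u)\Bigr]\ge\delta^{2^{d+1}c}.
\]
By~\eqref{eq:cube-control}, the left-hand side is a $1$-controlled functional of each $g_u$, whichever $1$-bounded functions occupy the other positions. By induction we can replace the $g_u$, one after the other, with members of $\cD_t$ at a polynomial loss. The resulting expression is $\cL(g')$ for some $g'\in\cD_{t+1}$, which proves the claim.

\paragraph{Conclusion.} By~\eqref{eq:game-control}, we can apply the claim to the $m$ arguments of $\Psi$ in turn. We obtain functions $g_j\in\cD_t$ with $|\Psi(g)|\ge|\Psi(f)|^C$, where $C$ does not depend on $n$ or $f$. Expand the conditional expectations in the definition of the $g_j$. All sampling is done independently in each row, so $\Psi(g)$ is an expectation of the kind that appears in the definition of decay for $P^{[t]}$. Hence $|\Psi(f)|\le\rho^{n/C}$. \qed

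\subsection{Proof of Lemma~\ref{lem:embed}}

The construction nests rearrangements of a multiset, in the spirit of Prouhet's construction of sets with equal power sums.

Let $G$ be a group of permutations of $Z$, acting on strings in $\Sigma^Z$. A \emph{family} is an indexed collection $X=(X_\alpha)_{\alpha\in A}$ of such strings. An \emph{$a$-cube of families} is a collection $(X^u)_{u\in\{0,1\}^a}$ such that $u\mapsto X^u_\alpha(z)$ is thin for every $\alpha$ and $z$.

\begin{definition}[Collapsible families]
A family is \emph{$a$-collapsible in $0$ steps} if its strings lie in a single $G$-orbit. It is \emph{$a$-collapsible in $t+1$ steps} if it equals $X^0$ for an $a$-cube in which all $X^u$ with $u\ne0$ are $a$-collapsible in $t$ steps. It is \emph{$a$-collapsible} if this holds for some number of steps.
\end{definition}

Constant cubes show that we can always increase the number of steps. Omitting, repeating or reindexing strings preserves collapsibility and the number of steps. Every family is $1$-collapsible, since one step can make all strings equal.

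Suppose that $|A|=2^r$, where $r\ge1$. For a bijection $g\colon\mathbb{Z}_2^r\to A$, define a string $Y_g$ on $\mathbb{Z}_2^r\times Z$ by $Y_g(i,z)=X_{g(i)}(z)$. We call $(Y_g)_g$ the family of \emph{arrangements} of $X$. Let $G'$ be the group of permutations $(i,z)\mapsto(i+v,\sigma_iz)$, where $v\in\mathbb{Z}_2^r$ and $\sigma_i\in G$. If $G$ is a $2$-group then so is $G'$.

\begin{lemma}\label{lem:collapse}
If $X$ is $a$-collapsible with respect to $G$, then its arrangements are $(a+1)$-collapsible with respect to $G'$.
\end{lemma}
\begin{proof}
We prove the conclusion under the weaker assumption that for some $e\in A$, the family $(X_\alpha)_{\alpha\ne e}$ is $a$-collapsible in $t$ steps. Fix $b\ne e$, and let $w$ be the number of $\alpha\ne e$ with $X_\alpha\ne X_b$. The proof is by induction on $t$, and for fixed $t$ by induction on $w$.

If $t=0$, then any two arrangements are in the same $G'$-orbit. We choose $v$ to match the positions of $X_e$, and choose the $\sigma_i$ to match all other strings.

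If $t>0$, take the $a$-cube given by the assumption. Add an $(a+1)$st bit, which replaces $X_e$ with the original string $X_b$. The first $a$ bits do not affect the string with index $e$, and the last bit affects only that string. So this is an $(a+1)$-cube of families, and taking arrangements gives an $(a+1)$-cube as well. We show that the arrangements at each non-zero vertex are $(a+1)$-collapsible.

If one of the first $a$ bits is set, then the assumption holds with $t-1$. The remaining vertex is the original family with $X_e$ replaced by $X_b$. If $w=0$, all its strings are equal, and so are its arrangements. Otherwise, choose $e'\ne e$ with $X_{e'}\ne X_b$. The strings with index other than $e'$ arise from $(X_\alpha)_{\alpha\ne e}$ by omitting one string and repeating another. So the assumption holds with $e'$ in place of $e$, with the same $t$ and $b$, and with $w-1$ in place of $w$.
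\end{proof}

For a string $X$ over $P$, let $\type(X)\in\mathbb{Z}^P$ count its entries. For $k\ge0$ we construct a set $Z_k$, a $2$-group $G_k$ of its permutations, an index set $A_k$ of size $2^r$ with $r\ge1$, and strings $X^+_\alpha,X^-_\alpha\in P^{Z_k}$ for $\alpha\in A_k$, such that:
\begin{enumerate}[(i)]
\item For each $j$ there is a permutation $\theta_j$ of $A_k$ with $\pi_jX^-_\alpha=\pi_jX^+_{\theta_j\alpha}$ for all $\alpha$.
\item For each $j$, the family $(\pi_jX^+_\alpha)_\alpha$ is $(k+1)$-collapsible.
\item The sum $\sum_\alpha(\type(X^+_\alpha)-\type(X^-_\alpha))$ is a positive integer multiple of $\eta$.
\end{enumerate}
These properties are preserved if we add an index whose two strings both equal an existing $X^+_\alpha$. So we can always enlarge $A_k$ to the required size.

For $k=0$, let $Z_0$ be a point. Let the strings $X^+_\alpha$ and $X^-_\alpha$ list the positive and negative parts of $\eta$, with multiplicity. Property~(i) holds since $\eta$ is a cycle.

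To pass from $k$ to $k+1$, take the arrangements $Y_g^+$ of $X^+$ and $Y_g^-$ of $X^-$. Property~(i) holds since $\pi_jY_g^-=\pi_jY^+_{\theta_j\circ g}$. Property~(ii) is Lemma~\ref{lem:collapse}. Property~(iii) holds since each individual difference $\type(Y_g^+)-\type(Y_g^-)$ equals the previous sum.

Stop at $k=d-1\ge1$, and let $Z=Z_k$, $G=G_k$, and $\phi^\pm=Y_g^\pm$ for some bijection $g$. Then $\type(\phi^+)-\type(\phi^-)=N\eta$ for some $N\ge1$. By (i) and (ii), there exists $t$ such that for every $j$, the family $(\pi_j\phi^+,\pi_j\phi^-)$ is $d$-collapsible in $t$ steps.

Follow the $z$th entry of the first string through all the cubes witnessing this. We get a tree of depth $t$ with root $\pi_j\phi^+(z)$. Together with $\phi^+(z)$, these $m$ trees form an element $\iota(z,0)$ of $P^{[t]}$. Define $\iota(z,1)$ in the same way from the second string.

Each leaf corresponds to a family $(s^+,s^-)$ which is collapsible in $0$ steps, so $s^-=s^+\circ\sigma$ for some $\sigma\in G$. The value of this leaf at $\iota(z,a)$ is therefore $s^+(\sigma^az)$, which is a function of a view of the $G$-game. Finally, the phase $\tau\circ\iota$ is twisted, since
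\[
 \prod_z\frac{\tau(\phi^+(z))}{\tau(\phi^-(z))}=\Bigl(\prod_p\tau(p)^{\eta(p)}\Bigr)^N.\tag*{\qedsymbol}
\]

\subsection{Proof of Lemma~\ref{lem:twogroup}}

We apply Cauchy--Schwarz along a sequence of reflections; compare~\cite{CL}.

We first claim that $G$ has an enumeration $c_1,\ldots,c_{|G|}$ such that for every $i$, the involution $\sigma\mapsto c_i\sigma^{-1}c_i$ preserves $\{c_1,\ldots,c_{i-1}\}$. A non-trivial $2$-group has a subgroup $H$ of index $2$. Enumerate it by induction as $h_1,h_2,\ldots$, and continue with $gh_1,gh_2,\ldots$ for some $g\notin H$. The involution given by $gh_i$ preserves $H$, and maps $gh_l$ to $gh_ih_l^{-1}h_i$. This proves the claim. Since the $i$th involution fixes $c_i$, it also preserves $S_i=\{c_{i+1},\ldots,c_{|G|}\}$.

We show by downward induction on $i$ that every twisted $S_i$-game decays. For $i=|G|$ there are no views. The phase of a twisted game is not constant, so we can take $\rho=|\E[\tau]|<1$.

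Now consider a twisted $S_{i-1}$-game, and let $c=c_i$. Condition on the view $c$ and apply Cauchy--Schwarz. This bounds the square of any correlation by a correlation in the \emph{doubled game}. Its elements are the pairs $(p,p')$ with the same view $c$, its phase is $\tau(p)\overline{\tau(p')}$, and its views are the views in $S_i$ of $p$ and of $p'$.

Let $R$ be the involution of $Z\times\{0,1\}$ which exchanges $(z,1)$ and $(cz,0)$. Then $p\mapsto(p,Rp)$ maps $Z\times\{0,1\}$ into the doubled game. The view $\sigma$ of $Rp$ equals $\sigma c^{-1}z$ for $p=(z,0)$, and $cz$ for $p=(z,1)$. Applying $c\sigma^{-1}$ turns these values into $z$ and $c\sigma^{-1}cz$. So up to renaming its values, this is the view $c\sigma^{-1}c\in S_i$ of $p$.

The new phase $\tau(p)\overline{\tau(Rp)}$ is twisted, since the product in the definition gets squared. By induction and Lemma~\ref{lem:pullback} the doubled game decays, and hence so does the $S_{i-1}$-game. \qed

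\section{Closeness to exact polymorphisms}\label{sec:junta}

In this section we prove Theorem~\ref{thm:junta}. The idea is that any bounded number of dense sets are met by a single minor of $f$ which is an exact polymorphism. We construct the minor by coupling row by row, as Marton~\cite{Mar} does in proving concentration of measure.

From now on $F(\omega)=(f_1(\pi_1\omega),\ldots,f_m(\pi_m\omega))$ and $\alpha=\min_p\mu(p)$. Constants may depend on $P,Q,\mu,K$, but not on $n$ or $\eps$.

\begin{definition}[Bundles]
A \emph{bundle} of width $R$ is a process $W_1,\ldots,W_n$ with values in $P^R$, adapted to a finite filtration $(\cF_i)$ with $\cF_0$ trivial. We view it as $R$ random elements of $P^n$. Let $q_i$ be the total variation distance between the law of $W_i$ given $\cF_{i-1}$ and the law of $(p,\ldots,p)$ for $p\sim\mu$, and let $\cE=\sum_iq_i^2$. The bundle is \emph{gentle} if $R\le C$ and $\E[e^{c\cE}]\le\eps^{-C}$ for constants $c,C>0$.
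\end{definition}

The constants in the conclusions of the next lemma depend on those in its assumptions. We use it only a bounded number of times.

\begin{lemma}\label{lem:gentle}
Let $W,W'$ be gentle bundles.
\begin{enumerate}[(a)]
\item Conditioning $W$ on an event $E\in\cF_n$ of probability at least $\eps^{O(1)}$ gives a gentle bundle.
\item There is a coupling under which $(W,W')$ is a gentle bundle.
\item Let $\psi_i\colon P^R\to P$ satisfy $\psi_i(p,\ldots,p)=p$, and let $\psi(W)=(\psi_i(W_i))_i$. Then for every $B\subseteq P^n$ we have $\Pr[\psi(W)\in B]\le\eps^{-O(1)}\mu^n(B)^{\Omega(1)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Consider the law of the atom of $\cF_i$ given $\cF_{i-1}$, before and after conditioning. Let $t_i$ be the distance between these two laws, and let $\lambda_i$ be the ratio of the old probability of the realized atom to the new one. Under the new measure, $\E[\sqrt{\lambda_i}\mid\cF_{i-1}]\le e^{-t_i^2/2}$ and $\prod_i\lambda_i=\Pr[E]$. Hence $\E[e^{\sum_it_i^2/2}\mid E]\le\Pr[E]^{-1/2}$. The new value of $\cE$ is at most $2\cE+2\sum_it_i^2$, and we conclude by Cauchy--Schwarz.

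(b) At step $i$, sample $p\sim\mu$. Advance each bundle by its own conditional law, optimally coupled with the constant tuple $p$. The resulting distance is at most $q_i+q_i'$, and we again apply Cauchy--Schwarz.

(c) Let $Z_i$ be the probability of $B$ under $\mu^n$, given that the first $i$ rows agree with $\psi(W)$. The law of $\psi_i(W_i)$ given $\cF_{i-1}$ has $\chi^2$-divergence at most $4q_i^2/\alpha$ from $\mu$. By Cauchy--Schwarz, $\E[\sqrt{Z_i}\mid\cF_{i-1}]\le e^{2q_i^2/\alpha}\sqrt{Z_{i-1}}$. Therefore $\E[1_{\psi(W)\in B}\,e^{-2\cE/\alpha}]\le\sqrt{\mu^n(B)}$, and H\"older's inequality finishes the proof.
\end{proof}

A \emph{switch} on $S\subseteq[n]$ is a gentle bundle $(\omega,\omega')$ such that $\omega,\omega'$ always agree outside $S$ and always satisfy $F(\omega)\ne F(\omega')$.

\begin{lemma}\label{lem:switch}
If the constant $C$ in Theorem~\ref{thm:junta} is large enough in terms of the gentleness constants, then there do not exist switches on $K+1$ disjoint sets.
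\end{lemma}
\begin{proof}
Suppose there are switches on disjoint sets $S_1,\ldots,S_{K+1}$. For each $j$ and $a\in V_j$, conditioning $\mu^n$ on $f_j=a$ gives a gentle bundle. Couple these bundles and the switches into one gentle bundle $W$.

Classify the rows $i$ for which $W_i$ is not a constant tuple, according to the value of $W_i$ and the set $S_k$ containing $i$ (if any). Identify the rows in each non-empty class to a single variable, and fix every other row to its common value. This turns $f$ into a tuple $g$ on a bounded number of variables.

Every input of $g$ corresponds to a matrix $\psi(W)$, where $\psi$ ranges over a fixed set of bounded size. By Lemma~\ref{lem:gentle}(c) and a union bound, with positive probability $F$ maps all these matrices into $Q$. Then $g$ is a polymorphism.

Every matrix in the bundle corresponds to an input of $g$. So each $g_j$ attains all values in $V_j$, and for each $k$, the tuple $g$ depends on a variable coming from $S_k$. Hence $g$ is not a $K$-junta, a contradiction.
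\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:junta}]
Let $B_i$ be the set of matrices at which changing row $i$ can change $F$. Let $J=\{i:\mu^n(B_i)>\eps^{C_1}\}$, where $C_1$ is chosen below, before $C$. For $i\in J$, resampling row $i$ and conditioning on a change in $F$ gives a switch on $\{i\}$. So $|J|\le K$.

We claim that for every $u\in P^J$, some value $b(u)$ of $F$ has probability at least $1-\eps$ given $\omega|_J=u$. Otherwise we can split the values into two sets, each of conditional probability at least $\eps$. Lemma~\ref{lem:gentle} then gives a gentle bundle $(\omega,\omega')$ with $\omega|_J=\omega'|_J=u$ and $F(\omega)\ne F(\omega')$. Its constants do not depend on $C_1$.

Let $h_i$ consist of the first $i$ rows of $\omega'$ and the remaining rows of $\omega$. Then $\Delta(i,i')=\Pr[F(h_i)\ne F(h_{i'})]$ satisfies the triangle inequality, and $\Delta(0,n)=1$. We have $\Delta(i-1,i)=0$ for $i\in J$, and $\Delta(i-1,i)\le\Pr[h_i\in B_i]$ for all $i$. By Lemma~\ref{lem:gentle}(c), we can choose $C_1$ so that $\Delta(i-1,i)\le\theta:=1/(2K+1)$ for all $i$.

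Starting with $i_0=0$, let $i_k$ be the first index after $i_{k-1}$ with $\Delta(i_{k-1},i_k)\ge\theta$. This distance is at most $2\theta$, so $i_1,\ldots,i_{K+1}$ all exist. Conditioning $(h_{i_{k-1}},h_{i_k})$ on a change in $F$ gives a switch on the interval $(i_{k-1},i_k]$. This contradicts Lemma~\ref{lem:switch}, and proves the claim.

For large $C$ we have $\eps^C<\alpha^K/2$, and so $b(u)\in Q$. The $j$th entry of $b(u)$ is the majority value of $f_j$ given that its input equals $\pi_ju$ on $J$, so it has the form $g_j(\pi_ju)$. Thus $g$ is a polymorphism which depends only on $J$ and is $\eps$-close to $f$.
\end{proof}

\section{Open questions}\label{sec:open}

\begin{open}
Does Theorem~\ref{thm:xor} hold without pairwise connectivity?
\end{open}

Sections~\ref{sec:main} and~\ref{sec:analytic} use connectivity only in order to apply that theorem. A positive answer would therefore prove the same-set hitting conjecture in full.

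\begin{open}
If $P$ is pairwise connected, is every approximate polymorphism close to an exact one?
\end{open}

This would imply Theorem~\ref{thm:main} with $\nu^n$ replaced by any distribution on $P^n$ whose columns have the right laws. Our proof uses the product structure of $\nu^n$.

\begin{open}
How does $\delta$ depend on $\eps$ in Theorem~\ref{thm:main}? Is the dependence polynomial when $\nu$ also has full support?
\end{open}

\end{document}
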